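\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Sharp Hardy--Sobolev inequalities via flat submanifolds]{Sharp Hardy--Sobolev inequalities via flat submanifolds: the exact range of symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weighted $L^2$-Hardy inequality for the distance from a flat submanifold of $\R^m$ is the endpoint of a family of Sobolev inequalities due to Maz'ya. We solve the symmetry problem for this family. In every dimension, in every codimension $k\geq2$ and for every subcritical exponent, the extremals are cylindrically symmetric if and only if the symmetric ground state is linearly stable, and a single curve separates symmetry from symmetry breaking. This is the counterpart, for singular sets of positive dimension, of the theorem of Dolbeault, Esteban and Loss on the Caffarelli--Kohn--Nirenberg inequalities. Sharp inequalities on cones of non-negative Ricci curvature follow.
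\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a submanifold of codimension $k$ in an $m$-dimensional Riemannian manifold and let $r:=d(N,\cdot)$. The weighted Hardy inequality associated with $N$ is
\begin{equation}\label{hardy}
\int|\nabla u|^pr^{p+\beta}\geq\left|\frac{\beta+k}{p}\right|^p\int|u|^pr^{\beta},
\end{equation}
for test functions $u$ supported away from $N$. Building on Barbatis, Filippas and Tertikas \cite{BFT}, Chen, Leung and Zhao \cite{CLZ} proved \eqref{hardy} for $1<p\ne k$ and $\beta<-k$ when $N$ is minimal and the ambient curvature is non-negative. The constant is that of the flat model
\[
N=\R^n\times\{0\}\subset\R^m=\R^n\times\R^k,\qquad x=(x',x''),\qquad r=|x''|.
\]
As recalled in \cite{CLZ}, Hardy inequalities are limiting cases of weighted Sobolev inequalities. In the flat model with $p=2$ these are the inequalities of Maz'ya \cite{Ma},
\begin{equation}\label{mazya}
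\int_{\R^m}|\nabla u|^2r^{2+\beta}dx\geq S\left(\int_{\R^m}|u|^qr^{\frac{q(m+\beta)}2-m}dx\right)^{\frac2q},\quad\forall\,u\in C_0^\infty(\R^m\backslash N),
\end{equation}
where $2<q<2m/(m-2)$ and $S=S(\beta,q)$ is the best constant. At $q=2$ they reduce to \eqref{hardy}.

For $q>2$ the constant is attained in the completion of $C_0^\infty(\R^m\backslash N)$, and the basic question is whether the extremals are \emph{cylindrically symmetric}, that is, functions of $(x',r)$. If they are, then $S$ and the extremals are determined by an ordinary differential equation. We write $S^*$ for the best constant among cylindrically symmetric functions.

When $N$ is a point, \eqref{mazya} is the Caffarelli--Kohn--Nirenberg inequality \cite{CKN}. Catrina and Wang \cite{CW} discovered that symmetry can fail, and Felli and Schneider \cite{FS} found the curve on which the radial solution becomes linearly unstable. Dolbeault, Esteban and Loss \cite{DEL} proved that symmetry holds all the way to this curve; see \cite{FLZ} for $p\neq2$. Such a statement is not automatic: in related interpolation inequalities symmetry breaks while the symmetric solution is still a local minimum \cite{DETT}.

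Much less is known for $n\geq1$. Existence of extremals is treated in \cite{BT,TT,Mu}. Rearrangement gives symmetry when $|\beta+k|\leq k-2$ (cf. \cite{SSW,GM}), and Gazzini and Musina \cite{GM} showed that symmetry breaks when $|\beta+k|$ is large. Symmetric solutions are understood through hyperbolic geometry \cite{FMS,CFMS,MS}; see \cite{LM,CMN} for more recent work. To our knowledge the exact range of symmetry has not been determined in the literature. A basic obstacle is that, in contrast with \cite{DEL}, neither the symmetric solution nor its unstable mode is explicit in general.

We now state the answer. For $\beta\neq-k$ set
\[
a:=|\beta+k|,\qquad\lambda:=\frac{a^2-n^2}4 .
\]
Let $U=U_a\in H^1(\Hy^{n+1})$ be the positive radial solution of $-\Delta U+\lambda U=U^{q-1}$ on hyperbolic space. Let $-\mu(a)$ be the lowest eigenvalue of $-\Delta+\lambda-(q-1)U^{q-2}$ on $L^2(\Hy^{n+1})$. We regard $(x',r)$ as a point of the upper half-space model of $\Hy^{n+1}$.

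\begin{theorem}\label{main}
Let $n\geq1$, $k\geq2$, $m=n+k$, $2<q<2m/(m-2)$ and $\beta\neq-k$. Then the following statements hold.
\begin{itemize}
\item[(a)] If $\mu(a)\leq k-1$, then $S=S^*$. Up to constant multiples, dilations and translations along $N$, the only extremal of \eqref{mazya} is $r^{-(m+\beta)/2}U_a(x',r)$.
\item[(b)] If $\mu(a)>k-1$, then $S<S^*$ and no extremal is cylindrically symmetric.
\item[(c)] The function $\mu$ is continuous and strictly increasing, and $\mu(a_*)=k-1$ for exactly one $a_*=a_*(n,k,q)$. Hence symmetry holds if and only if $|\beta+k|\leq a_*$. Moreover $k-2<a_0<a_*<\frac4{q-2}-n$, where $a_0$ is the positive root of
\begin{equation}\label{a0}
(a_0+n)\big((q+2)a_0+(q-2)n\big)=\frac{16(k-1)}{q-2}.
\end{equation}
\end{itemize}
\end{theorem}

Two comments are in order.
\begin{itemize}
\item Part (b) is the usual second variation argument. The substance of the theorem is (a), which includes the threshold itself. For $n=0$, equation \eqref{a0} is the Felli--Schneider curve. For $n\geq1$ we have a closed formula for the threshold only along the family in Section \ref{secex}.
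\item The theorem concerns extremals and $p=2$. We do not classify all positive solutions of the Euler--Lagrange equation.
\end{itemize}

The result passes to cones of non-negative Ricci curvature.

\begin{corollary}\label{cone}
Let $n,q$ be as above, let $k\geq3$, and let $\Sigma$ be a closed connected $(k-1)$-manifold with $\mathbf{Ric}_\Sigma\geq k-2$. Replace $\R^k$ in \eqref{mazya} by the metric cone over $\Sigma$, with $r$ the distance from $\R^n\times\{\text{vertex}\}$. If $0<|\beta+k|\leq a_*$, then the best constant is $\big(\operatorname{vol}\Sigma/\operatorname{vol}\Sp^{k-1}\big)^{1-2/q}S^*$.
\end{corollary}

Our method differs from the flow argument of \cite{DEL}, although we use the same pressure variable. We work on $\Hy^{n+1}\times\Sp^{k-1}$ and retain only two Lebesgue norms of a function on each sphere. A sharp inequality on the sphere bounds the energy from below by a one-dimensional functional of these norms. Linear stability is used to construct a solution of a Riccati equation, which makes this bound accurate enough at the threshold. The one-dimensional problem is then solved by shooting. Only monotonicity properties of $U$ are needed.

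Section \ref{secgs} establishes these properties, and Section \ref{secric} constructs the Riccati solution. The inequality on the sphere is proved in Section \ref{secsph} and the one-dimensional inequality in Section \ref{secone}. Theorem \ref{main} and Corollary \ref{cone} are proved in Section \ref{secproof}, and Section \ref{secex} gives explicit examples. Appendix \ref{app} contains the proof of a lemma on a family of special functions.

\section{Ground states on hyperbolic space}\label{secgs}

\subsection{Fermi coordinates}
Throughout the paper we set
\[
\ell:=k-1,\qquad\nu:=\frac2{q-2},\qquad L:=2\nu+1,\qquad\Lambda:=\frac\lambda\nu,\qquad\alpha:=\frac{n+a}{2\nu}.
\]
The condition $q<2m/(m-2)$ means $L>n+\ell$. Note that $\Lambda=\nu\alpha^2-n\alpha$ and $L\alpha-n=a+\alpha$.

In Fermi coordinates $(x',r,\theta)$ about $N$, the metric $r^{-2}dx^2$ is the product metric of $\Hy^{n+1}\times\Sp^\ell$. Since $\Delta_{\Hy}r^s=s(s-n)r^s$, the substitution $v=r^{(m+\beta)/2}u$ turns \eqref{mazya} into
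\begin{equation}\label{product}
\cE(v):=\int_{\Hy^{n+1}\times\Sp^\ell}\big(|\nabla v|^2+\lambda v^2\big)\geq S\|v\|_q^2 .
\end{equation}
As $a>0$, the form $\cE$ is equivalent to the squared $H^1$-norm. We use two known facts.
\begin{itemize}
\item The constant $S$ is attained in $H^1$ \cite{Mu}. By elliptic regularity and the maximum principle, extremals are smooth and do not vanish.
\item The constant $S^*$ is attained. Every positive $H^1$-solution of $-\Delta U+\lambda U=U^{q-1}$ on $\Hy^{n+1}$ is a function of the distance $t$ from some point, with $U'<0$ for $t>0$ and $U'/U\to-\nu\alpha$ as $t\to\infty$ \cite{MS}.
\end{itemize}

Fix such a $U$, and define
\[
\nu(\nu+1)f^2:=U^{q-2},\quad y:=-\frac{f'}f,\quad J:=\sinh^nt,\quad\varpi:=U^2J,\quad\omega_0:=\frac nL,\quad\omega:=\omega_0\coth t,
\]
with $f>0$. Then $\varpi'/\varpi=L\omega-2\nu y$, $y(0)=0$, $y>0$ on $(0,\infty)$, $y(\infty)=\alpha$, and
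\begin{equation}\label{yeq}
y'=(\nu+1)f^2+\nu y^2-L\omega y-\Lambda .
\end{equation}
We also need the functions
\[
\Pi:=f^2+y^2,\quad B:=y'-f^2,\quad\zeta:=\omega-y,\quad\Theta:=f^2+\zeta^2,\quad K:=B-\omega'-\omega\zeta .
\]
The definitions and \eqref{yeq} give
\begin{equation}\label{basic}
\Pi'=2yB,\qquad\zeta'=-f^2-\omega\zeta-K,\qquad\Theta'=-2(\omega\Theta+\zeta K),\qquad K=\nu\Theta-H,
\end{equation}
where
\[
H:=(\nu+1)\omega^2+\omega'+\Lambda=H_\infty+\gamma(\omega^2-\omega_0^2),\qquad\gamma:=\nu+1-\frac Ln,
\]
and $H_\infty$ is a constant.

Writing radial test functions as $Ug$, we have
\begin{equation}\label{mu}
\mu(a)=\sup_g\frac{\int_0^\infty\big((L+1)f^2g^2-g'^2\big)\varpi\,dt}{\int_0^\infty g^2\varpi\,dt}.
\end{equation}
The choice $g=1$ shows that $\mu>0$, so $-\mu$ lies below the essential spectrum. The supremum is therefore attained by a positive solution of $\mathcal Lg=\mu g$, where
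\[
\mathcal Lg:=g''+(L\omega-2\nu y)g'+(L+1)f^2g .
\]
By \eqref{yeq},
\begin{equation}\label{Gamma}
\mathcal Lf=\Gamma f,\qquad\Gamma:=\Lambda+(\nu+1)\Pi,\qquad\Gamma(\infty)=\alpha(a+\alpha).
\end{equation}

\subsection{Comparison of ground states}
Up to a positive factor, $K$ is a Poho\v zaev function of the kind used for uniqueness in \cite{MS,SW}.

\begin{lemma}\label{Kpos}
$K>0$ on $(0,\infty)$.
\end{lemma}
\begin{proof}
We have $K\sim\omega_0(1-\omega_0)t^{-2}$ as $t\to0$ and $K(\infty)=\omega_0(a+\alpha)/L$. So $K$ is positive near both ends. By \eqref{basic},
\[
K'+2(\omega+\nu\zeta)K=-2\omega H_1,\qquad H_1:=H_\infty-\gamma(\omega_0^{-1}-1)(\omega^2-\omega_0^2).
\]
If $K\leq0$ somewhere, then $H_1$ is positive at some point and negative at a later one. For $n\geq2$ this is impossible, since $\gamma>0$ and $H_1$ increases. For $n=1$ we have $\gamma<0$. Then $H_1>0$ if $H_\infty\geq0$, while $K=\nu\Theta-H>0$ if $H_\infty<0$.
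\end{proof}

\begin{lemma}\label{coop}
Let $\tilde f>0$ and $\tilde y=-\tilde f'/\tilde f$ solve \eqref{yeq} on a subinterval of $(0,\infty)$, with $\Lambda$ replaced by $\Lambda+\varepsilon$. Suppose $\varepsilon\tilde y\geq0$. Define $\tilde\zeta,\tilde\Theta$ as above, and set $\chi:=\tilde y-y$ and $X:=(\nu+1)(\tilde\Theta-\Theta)-\varepsilon$. If $\chi\leq0$ and $X<0$ at some point, then $\chi<0$ and $X<0$ at all later points.
\end{lemma}
\begin{proof}
Subtracting the two versions of \eqref{basic} gives
\begin{equation}\label{chiX}
\left(\frac{\chi}{f\tilde fJ^{1/L}}\right)'=\frac X{f\tilde fJ^{1/L}},\qquad
X'+2(\omega+\nu\tilde\zeta)X=(L+1)K\chi-2\varepsilon\tilde y .
\end{equation}
The assertion follows because $K>0$.
\end{proof}

\begin{lemma}\label{mono}
The radial solution $U_a$ is unique, and $\mu$ is continuous and strictly increasing. If $\alpha\geq1$, then $\mu(a)\geq L-n>\ell$.
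\end{lemma}
\begin{proof}
Let $\tilde U$ be a radial solution with parameter $\tilde a\geq a$, so that $\varepsilon\geq0$ in Lemma \ref{coop}. By \eqref{yeq},
\begin{equation}\label{chieq}
\chi'+(L\omega-2\nu\tilde y)\chi+\nu\chi^2+\varepsilon=(\nu+1)(\tilde f^2-f^2).
\end{equation}
We claim that $\chi\geq0$. Suppose not. The quotient differentiated in \eqref{chiX} tends to $0$ as $t\to0$, since $n<L$. Hence $\chi<0$ and $X<0$ at some point. Lemma \ref{coop} and \eqref{chiX} then give $\chi\leq-c_0f\tilde fJ^{1/L}$ for large $t$, with $c_0>0$. If $\varepsilon>0$, this contradicts $\chi(\infty)>0$. If $\varepsilon=0$, then $\chi\to0$ and $L\omega-2\nu\tilde y\to-a<0$, so \eqref{chieq} gives $\chi=O(f^2+\tilde f^2)$. Thus $\chi$ is integrable, $\tilde f/f$ has a positive limit, and $\chi=O(f\tilde f)$. This is again a contradiction, and the claim is proved.

When $\varepsilon=0$ we may exchange $U$ and $\tilde U$. Hence $\chi\equiv0$, and $\tilde f=f$ by \eqref{chieq}. Uniqueness and the compactness of the radial embedding $H^1\subset L^q$ imply that $U_a$ depends continuously on $a$ in $L^q$. So $\mu$ is continuous.

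Let $g>0$ attain \eqref{mu}. The function $\varpi g'$ vanishes at $0$ and at $\infty$. Its derivative $(\mu-(L+1)f^2)\varpi g$ changes sign once, from negative to positive. Hence $g'\leq0$. Using \eqref{chieq} and integrating by parts, we find
\[
\int\big((L+1)\tilde f^2g^2-g'^2\big)\tilde\varpi=\int\big((\mu+2\varepsilon+2\nu\chi^2)g^2-(2\nu+4)\chi gg'\big)\tilde\varpi .
\]
Therefore $\mu(\tilde a)\geq\mu(a)+2\varepsilon$. Finally, for $\alpha=1$ we have $f=1/\cosh t$ and $\Gamma\equiv L-n$, so $\mu=L-n$ by \eqref{Gamma}.
\end{proof}

\subsection{Monotonicity estimates}

\begin{lemma}\label{est}
Suppose $\alpha<1$. Then:
\begin{itemize}
\item[(i)] $B>0$, so that $\Pi$ and $\Gamma$ are strictly increasing;
\item[(ii)] $K/\omega^2$ is decreasing, with limit $(a+\alpha)/n$;
\item[(iii)] $\Theta$ is strictly decreasing, and so is $j\Theta-K$ whenever $j>\nu$ and $j\geq(L-n)/n$.
\end{itemize}
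\end{lemma}
\begin{proof}
Set $T:=\tanh^2t$, $z:=y\coth t$ and
\[
Z:=-B'-yB,\qquad R:=K-\frac{L-n}n\,\omega^2=B-\omega_0(1-z).
\]
Differentiating $B=\nu\Pi-nz-\Lambda$ gives
\begin{equation}\label{ZR}
nz'=Z+LyB,\qquad R'=-\frac{2\nu}LZ,\qquad\Big(\frac Bf\Big)'=-\frac Zf .
\end{equation}
Substituting $y=z\tanh t$ into $y''+2yy'=B'+2yB=(L+1)yB-nz'$, we get
\[
z''+\big((n+2)\coth t-2\tanh t+2y\big)z'=2z(1-T)(1-z)+(L+1)zB .
\]
Now differentiate $Z=nz'-LyB$ and use $n(1-z)=L(B-R)$. The result is
\begin{equation}\label{Zeq}
Z'+AZ=-Lz\,Y,\qquad Y:=2(1-T)R+\omega_0^{-1}TBK,
\end{equation}
where $A=(n+2)\coth t+(B/\omega_0-2)\tanh t+(2-L)y$. Let $\mathcal I>0$ satisfy $\mathcal I'=A\mathcal I$. Then $\mathcal IZ\to0$ as $t\to0$.

Where $B>0$ we can write $Y=B(1-\omega_0+RG)$, with
\[
G:=\frac{2(1-T)}B+\frac T{\omega_0},\qquad G'=\frac{2(1-T)\tanh t}B\left(\frac R{\omega_0}-1+\frac Z{B\tanh t}\right).
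\]
Consequently,
\begin{equation}\label{RG}
(RG)'>0\quad\text{wherever }B>0,\ R<0\text{ and }Z\leq0 .
\end{equation}

We claim that $Z>0$. We have $B'=(2\nu y-L\omega)B-L(\omega f^2+\omega'y)$ and $B(\infty)=0$. Also $\omega'=o(f^2)$ at infinity, because $\alpha<1$. It follows that
\[
B\sim\frac{nf^2}{a+2\alpha},\qquad Z\sim\frac{n\alpha f^2}{a+2\alpha}\qquad\text{as }t\to\infty .
\]
Suppose that $Z$ has a last zero $t_1>0$. Then $B(t_1)>0$ by \eqref{ZR}, and $Y(t_1)\leq0$ by \eqref{Zeq}. Hence $R(t_1)<0$. By \eqref{RG} we have $Y<0$ immediately to the left of $t_1$, and so $Z<0$ there.

Let $(t_2,t_1)$, $t_2\geq0$, be the maximal interval on which $Z<0$. On it $R<0$ and $B/f$ increases. On the final part of the interval, where $B>0$, we have $Y<0$ by \eqref{RG}. Where $B\leq0$ we have $Y<0$ by Lemma \ref{Kpos}. Thus $\mathcal IZ$ is strictly increasing on $(t_2,t_1)$, although it vanishes at both ends. This proves the claim.

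Now $B=f\int_t^\infty Z/f>0$, which is (i). If $R(0)\geq0$, then $Y(0)=2R(0)+(1-\omega_0)B(0)>0$, and \eqref{Zeq} would make $Z$ negative near $0$. So $R$ is negative and decreasing, which gives (ii). Finally, \eqref{ZR} and $K=\nu\Theta-H$ yield
\[
K'=-\frac{2\nu}LZ+\frac{2(L-n)}n\,\omega\omega',\qquad\Theta'=-\frac2LZ+2\omega\omega',
\]
and (iii) follows.
\end{proof}

\section{A Riccati comparison function}\label{secric}

The range left open by rearrangement is the following.

\begin{assumption}\label{A}
$a>\ell-1$ and $\mu(a)\leq\ell$. In particular $\alpha<1$, by Lemma \ref{mono}.
\end{assumption}

\begin{proposition}\label{ric}
Under Assumption \ref{A}, there exist $\kappa\in C^1[0,\infty)$ with $\kappa(0)=0$ and a locally Lipschitz function $\sigma$ on $(0,\infty)$ such that
\begin{equation}\label{keq}
\kappa'+(L\omega-2\nu y)\kappa=(L+1)f^2+\kappa^2-\sigma\vartheta,\qquad\vartheta:=f^2+\kappa^2,
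\end{equation}
and such that, on $(0,\infty)$,
\begin{itemize}
\item[(i)] $\max\{0,-\zeta\}<\kappa\leq y$ and $\vartheta<1$;
\item[(ii)] $\ell\leq\sigma<L$ and $\sigma\vartheta\leq\ell$;
\item[(iii)] $E:=\kappa'+\kappa y-\vartheta\geq0$, and $\sigma'\geq-2\sigma\kappa E/\vartheta$ almost everywhere.
\end{itemize}
\end{proposition}

\begin{proof}
Put $d:=L-n-\ell>0$. Since $a>\ell-1$,
\begin{equation}\label{arith}
a+\alpha>\ell-\frac d{L-1}\geq\ell-\frac{\ell d}{L-\ell}=\frac{\ell n}{L-\ell}.
\end{equation}

\noindent\textbf{Step 1: shooting.} For $s\in[0,\ell]$ let $\kappa$ be the maximal solution of \eqref{keq} with $\kappa(0)=0$ and with $\sigma\vartheta$ replaced by
\[
\eta:=\max\{s,\ell\vartheta\}.
\]
The integral form $\kappa=\varpi^{-1}\int_0^t((L+1)f^2+\kappa^2-\eta)\varpi$ shows that $\kappa$ exists, is unique and depends continuously on $s$. Set $\delta:=y-\kappa$, so that $\kappa+\zeta=\omega-\delta$. By \eqref{yeq} and \eqref{basic},
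\begin{align*}
\kappa'+A_0\kappa&=b_0:=(L+1)f^2-\max\{s,\ell f^2\},\\
\delta'+A_1\delta&=b_1:=\max\{s,\ell\Pi\}-\Gamma,\\
(\kappa+\zeta)'+A_2(\kappa+\zeta)&=b_2:=L\Theta-K-\max\{s,\ell\Theta\}.
\end{align*}
Here the $A_i$ are locally bounded for $t>0$, and $A_0,A_1=n/t+O(1)$ near $0$.

If $b_0$ or $b_1$ is non-positive at some point, then it is negative at all later points. For $b_0$ this holds because $f$ decreases and $L+1>\ell$. For $b_1$ it holds because $\Gamma$ increases, and because $\ell\Pi-\Gamma$ is an affine function of $\Pi$ whose value at $\Pi=\alpha^2$ is $\alpha((\ell-1)\alpha-a)<0$. Therefore each of $\kappa$ and $\delta$ is positive on an initial interval, possibly empty or the whole interval of existence, and negative beyond it.

Call $s$ \emph{low} if $\delta<0$ somewhere, and \emph{high} if $\kappa<\max\{0,-\zeta\}$ somewhere. Both conditions are open in $s$. We claim:
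\begin{equation}\label{claim}
\text{if $\kappa\leq\max\{0,-\zeta\}$ at some $t>0$, then $s$ is high, $s$ is not low, and $s>0$.}
\end{equation}
If $\kappa\leq0$ at some $t>0$, then $s>0$ and $\kappa<0<\delta$ afterwards, so \eqref{claim} holds. Otherwise let $t_1$ be the first zero of $\kappa+\zeta$. Then $\zeta(t_1)<0$ and $b_2(t_1)\leq0$. Also $b_1(0)>0$, because $\delta(t_1)>0$. We check that $s>\ell\Theta(t_1)$.
\begin{itemize}
\item If $\Lambda\geq0$, then $\ell\Pi-\Gamma<0$ everywhere, so $s>\Gamma(0)>\ell f(0)^2$. Moreover $f(0)^2>\Theta(t_1)$, since $\Theta$ decreases and equals $f^2$ at a zero of $\zeta$ preceding $t_1$.
\item If $\Lambda<0$, then $a<n$, and so $\ell\leq n$. Lemma \ref{est}(iii) applies with $j=L-\ell$. The limit of $(L-\ell)\Theta-K$ is $L^{-2}(a+\alpha)\big((L-\ell)(a+\alpha)-n\big)$, which is positive by \eqref{arith}. Hence $L\Theta-K>\ell\Theta$, and $b_2(t_1)\leq0$ forces $s>\ell\Theta(t_1)$.
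\end{itemize}
Thus $s>0$ and $s\geq(L\Theta-K)(t_1)$. Since $L\Theta-K$ is strictly decreasing, $b_2<0$ after $t_1$. So $\delta>\omega$ after $t_1$, and \eqref{claim} is proved.

Next, $s=\ell$ is not low. Otherwise let $t_1\geq0$ be the point beyond which $\delta<0$. On $(0,t_1)$ we have $0<\kappa<y$, so $\vartheta<1$ and $\eta=\ell$. On $(t_1,\infty)$ we have $b_1<0$, so $\Gamma>\ell$. Define $g>0$ by $-g'/g=\kappa$ on $[0,t_1]$ and $-g'/g=y$ on $[t_1,\infty)$. Then $g\in C^1$, with $\mathcal Lg=\ell g$ on the first interval and $\mathcal Lg=\Gamma g$ on the second. By \eqref{mu} we get $\mu(a)>\ell$, a contradiction.

The low and the high parameters form disjoint open subsets of $[0,\ell]$, while $0$ is not high and $\ell$ is not low. Hence some $s$ is neither, and we fix it. By \eqref{claim} its solution is global and satisfies (i), since $\vartheta\leq\Pi<\alpha^2<1$.

\smallskip
\noindent\textbf{Step 2: the sign of $E$.} Direct computation gives
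\begin{gather}
E=L(f^2-\kappa\zeta)-\eta=L\vartheta-L\kappa(\omega-\delta)-\eta,\label{E1}\\
\delta'=B-E+\kappa\delta,\qquad\vartheta'=2(\kappa E-\delta\vartheta),\label{E2}\\
E'+(\omega+\delta+L\zeta)E=L\kappa K-(\omega+\delta)\eta-\eta'.\label{E3}
\end{gather}
Suppose that $E<0$ on a maximal interval $(t_1,t_2)$. The product of $E$ with an integrating factor of \eqref{E3} vanishes at $t_1$, also when $t_1=0$. On $(t_1,t_2)$ the function $\vartheta$ decreases, so $\{\ell\vartheta>s\}$ is an initial subinterval. There \eqref{E3} reads
\[
E'+(\omega+\delta+L\zeta+2\ell\kappa)E=L\kappa K-\ell\vartheta(\omega-\delta),
\]
and \eqref{E1} gives $L\kappa\omega\geq(L-\ell)\vartheta$. By Lemma \ref{est}(ii) and \eqref{arith},
\[
L\kappa K\geq(L-\ell)\vartheta\omega\,\frac{a+\alpha}n>\ell\vartheta\omega .
\]
This would make $E$ positive. So the subinterval is empty, and $\eta=s>0$ on $(t_1,t_2)$.

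Put $\Xi:=s(\omega+\delta)/(L\kappa K)$, so that the right side of \eqref{E3} is $L\kappa K(1-\Xi)$. Then $\Xi>1$ at points arbitrarily close to $t_1$. We now use \eqref{E2}, $B=K+\omega'+\omega\zeta$, $\kappa'=f^2+E-\kappa\delta$ and $f^2=\kappa\zeta+(s+E)/L$ to obtain
\[
\frac{\Xi'}\Xi=\frac{K(1-\Xi)}{\omega+\delta}-E\left(\frac1{\omega+\delta}+\frac{L+1}{L\kappa}\right)+\frac{2y\delta}{\omega+\delta}+\left(\frac{2\omega'}{\omega+\delta}-\frac{K'}K\right).
\]
The last bracket is non-negative, because $K'/K\leq2\omega'/\omega<0$ by Lemma \ref{est}(ii). Hence $\Xi'/\Xi\geq K(1-\Xi)/(\omega+\delta)$, and so $\Xi>1$ on $(t_1,t_2)$. By \eqref{E3}, $E$ cannot return to zero, so $t_2=\infty$. But then $\delta'>\kappa\delta$ on $(t_1,\infty)$, while $\kappa>-\zeta\to(a+\alpha)/L>0$. Thus $\delta\to\infty$, contradicting $\delta<\omega$. Therefore $E\geq0$.

\smallskip
\noindent\textbf{Step 3.} Set $\sigma:=\eta/\vartheta=\max\{s/\vartheta,\ell\}$. Then $\sigma\geq\ell$ and $\sigma\vartheta\leq\ell$, and $\sigma<L$ by \eqref{E1}. Almost everywhere $\sigma'$ equals $0$ or $-\sigma\vartheta'/\vartheta$, so \eqref{E2} completes the proof of (iii).
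\end{proof}

\section{A sharp inequality on the sphere}\label{secsph}

The inequality of this section involves the exponents $L/\nu=2+1/\nu$ and $q=2+2/\nu$. The same pair occurs in the Gagliardo--Nirenberg inequalities of Del Pino and Dolbeault \cite{DD} and in the weighted Yamabe problem of Case \cite{Ca}. See also \cite{GN} for related inequalities on the sphere.

For real $\sigma\in[1,L)$, let $\langle\cdot\rangle_\sigma$ denote the average over $x\in[-1,1]$ with weight $(1-x^2)^{\sigma/2-1}$. For $\tau\in[0,1)$ let $P=C-Dx$, where $D=\tau C$ and $C>0$ is fixed by $\langle P^{-L}\rangle_\sigma=1$. Define
\begin{gather*}
M:=\langle P^{-L-1}\rangle_\sigma,\qquad e:=M-1,\qquad\bar x:=M^{-1}\langle xP^{-L-1}\rangle_\sigma,\qquad W:=C^2-D^2,\\
F:=\big\langle(1-x^2)(\partial_xP^{-\nu})^2+\nu(\sigma-\nu-1)P^{-2\nu}\big\rangle_\sigma .
\end{gather*}
The next lemma is proved in Appendix \ref{app}.

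\begin{lemma}\label{family}
The map $\tau^2\mapsto e$ is a diffeomorphism of $[0,1)$ onto $[0,\infty)$. Thus $C,W,F$ are smooth functions of $(e,\sigma)$, and $C=W=1$ at $e=0$. Moreover:
\begin{itemize}
\item[(i)] $C-D\bar x=1/M$, $\ F=\nu(\sigma-L-1)C+\nu(\nu+1)WM$, and $\partial_eF=\nu^2W$;
\item[(ii)] $M\partial_eW\geq\frac{2(L-\sigma)}{L+1}W$, and $C>D/\bar x>0$ when $e>0$;
\item[(iii)] $W(e,\sigma)$ is non-increasing in $\sigma$;
\item[(iv)] with $C>D\geq0$ and $\sigma$ as independent variables, $0\leq-2\sigma\partial_\sigma\langle P^{-L}\rangle_\sigma\leq D\,\partial_D\langle P^{-L}\rangle_\sigma$.
\end{itemize}
\end{lemma}

It follows that
\begin{equation}\label{Q}
F=\nu(\sigma-\nu-1)+\nu^2e+Q,\qquad Q(e,\sigma):=\nu^2\int_0^e\big(W(e',\sigma)-1\big)\,de'.
\end{equation}
The function $Q$ is non-negative, convex in $e$ and non-increasing in $\sigma$.

From now on, integrals over $\Sp^\ell$ are taken with respect to the uniform probability measure. For $w>0$ on $\Sp^\ell$, define $p>0$ and $e\geq0$ by
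\begin{equation}\label{pe}
p^{-L}=\int_{\Sp^\ell}w^{L/\nu},\qquad p^{-L-1}(1+e)=\int_{\Sp^\ell}w^q .
\end{equation}

\begin{proposition}\label{sphere}
Every smooth $w>0$ on $\Sp^\ell$ satisfies
\[
\int_{\Sp^\ell}\big(|\nabla w|^2+\nu(\ell-\nu-1)w^2\big)\geq p^{-2\nu}F(e,\ell).
\]
\end{proposition}
\begin{proof}
We may assume $p=1$, and also $e>0$, since $e=0$ only for constants. Minimize the left side over $H^1(\Sp^\ell)$ under the constraints \eqref{pe} on $|w|$. The exponents are subcritical, so a minimizer exists. By rearrangement we may take it non-negative and non-increasing in the polar angle $\phi\in[0,\pi]$. It is not constant, so the two constraints are independent and
\begin{equation}\label{ELs}
-\Delta w+\nu(\ell-\nu-1)w=c_1w^{1+1/\nu}+c_2w^{1+2/\nu}.
\end{equation}
Hence $w$ is positive and smooth. Put $P:=w^{-1/\nu}$, so that $P'\geq0$. Set
\[
C:=\frac{c_1}{\nu(\ell-L-1)},\qquad S_1:=P''+P-C,\qquad S_2:=P'\cot\phi+P-C .
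\]
Then $S_1=S_2$ at the poles, and \eqref{ELs} becomes
\[
P\big(S_1+(\ell-1)S_2\big)=(\nu+1)(P'^2+P^2-2CP)+c_2/\nu .
\]
Differentiation gives the linear system
\begin{equation}\label{S12}
S_2'=(S_1-S_2)\cot\phi,\qquad(P^{-L}S_1)'=-(\ell-1)P^{-L}\Big(\frac{P'}PS_2+(S_1-S_2)\cot\phi\Big).
\end{equation}
It implies
\begin{equation}\label{S3}
\big(\sin^\ell\phi\;P^{-L}(S_1-S_2)\big)'=(L+1-\ell)\sin^\ell\phi\;P^{-L-1}P'S_2 .
\end{equation}

Suppose $S_2\not\equiv0$. By \eqref{S12}, \eqref{S3} and Gronwall's lemma, $S_2$ vanishes at neither pole. By linearity we may assume $S_2(\pi)>0$. Move from $\pi$ towards $\pi/2$. As long as $S_2>0$, equation \eqref{S3} gives $S_1\leq S_2$, and then $(P^{-L}S_1)'\leq0$. So $P^{-L}S_2\geq P^{-L}S_1\geq(P^{-L}S_1)(\pi)>0$, and therefore $S_2>0$ on $[\pi/2,\pi]$.

On $[0,\pi/2]$, equation \eqref{S3} gives $(S_1-S_2)S_2\geq0$ as long as $S_2\neq0$, so $|S_2|$ is non-decreasing there. Thus $S_2>0$ on $[0,\pi]$. Integrating \eqref{S3} over $[0,\pi]$ now gives a contradiction.

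Hence $S_2\equiv0$, that is, $P=C-D\cos\phi$ with $0<D<C$. The minimum is therefore $F(e,\ell)$.
\end{proof}

\begin{corollary}\label{fibre}
Let $0<\vartheta<1$, $\ell\leq\sigma<L$ and $\sigma\vartheta\leq\ell$. Every smooth $w>0$ on $\Sp^\ell$ satisfies
\[
\mathcal D(w):=\int_{\Sp^\ell}\big(|\nabla w|^2+\nu\vartheta(\sigma-\nu-1)w^2\big)-\vartheta p^{-2\nu}F(e,\sigma)\geq0,
\]
with equality only for constants.
\end{corollary}
\begin{proof}
The Sobolev inequality of \cite{BV,Be} with exponent $2+1/\nu$ states that
\begin{equation}\label{beck}
\int|\nabla w|^2\geq\nu\ell\Big(p^{-2\nu}-\int w^2\Big).
\end{equation}
The right side is non-negative, and $(1-\vartheta)\ell\geq\vartheta(\sigma-\ell)$. Add $1-\vartheta$ times \eqref{beck} to $\vartheta$ times Proposition \ref{sphere}. Since $Q(e,\ell)\geq Q(e,\sigma)$, we get $\mathcal D(w)\geq0$.

A non-constant $w$ with $\mathcal D(w)=0$ would satisfy both \eqref{ELs} and the Euler--Lagrange equation $-\Delta w+\nu\ell w=c_3w^{1+1/\nu}$ of \eqref{beck}. Subtracting them shows that $w$ takes at most two values, which is impossible.
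\end{proof}

\section{A one-dimensional inequality}\label{secone}

Let Assumption \ref{A} hold, and let $\kappa,\sigma,\vartheta,E$ be as in Proposition \ref{ric}. Let $I=[t_0,t_1]\subset(0,\infty)$. For functions $p>0$ and $e\geq0$ on $I$, write $\chi:=p'/p$ and $M:=1+e$, and define
\begin{align*}
\cR_I(p,e)&:=\int_Ip^{-2\nu}\left[\frac{\nu^2(\chi-\kappa e)^2}M+\vartheta Q(e,\sigma)+\nu(\nu+1+\nu e)f^2\right]\varpi\,dt,\\
\cM_I(p,e)&:=\int_Ip^{-L-1}Mf^2\varpi\,dt .
\end{align*}

\begin{proposition}\label{oned}
For every Lipschitz $p>0$ and every bounded measurable $e\geq0$,
\[
\cR_I(p,e)\geq\nu(\nu+1)\,\cM_I(p,e)^{2/q}\,\cM_I(1,0)^{1-2/q}.
\]
\end{proposition}

\begin{proof}
We drop the index $I$. The quotient $\cR/\cM^{2/q}$ is unchanged when $p$ is multiplied by a constant. We must show that $(1,0)$ minimizes it.

\smallskip
\noindent\textbf{Step 1: existence of a minimizer.} Since $\max_I\sigma<L$, Lemma \ref{family}(ii) shows that $Q$ grows at least like a power of $e$ greater than one. By Young's inequality, the bracket in $\cR$ is at least a positive multiple of $1+e^h+|\chi|^h$ for some $h>1$. The bracket is also convex in $(\chi,e)$.

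Fix a large $\bar p$ and minimize the quotient subject to $1=\min p\leq\max p\leq\bar p$. Since $\cM\lesssim1+\int e$, minimizing sequences $(\log p,e)$ are bounded in $W^{1,h}\times L^h$. A minimizer exists by weak lower semicontinuity. We show that its maximum is bounded independently of $\bar p$; the implied constants below do not depend on $\bar p$.

By the Cauchy--Schwarz inequality,
\[
1=\max p^{-L}\lesssim\int_Ip^{-L}\big(M+|\chi-\kappa e|\big)\lesssim(\cR\cM)^{1/2}.
\]
Also $\cR\lesssim\cM^{2/q}$, by comparison with $(1,0)$. Hence $\cM\gtrsim1$ and $\cR/\cM\lesssim1$.

For $l>1$ let $\cR^l,\cM^l$ be the contributions of the set $\{p>l\}$, so that $\cM^l\lesssim l^{-2}\cR^l$. Replace $(p,e)$ by $(l,0)$ on this set. Minimality gives
\[
\cR-\cR^l+O(l^{-2\nu})\geq\cR\,(1-\cM^l/\cM)^{2/q}\geq\cR-O(l^{-2})\cR^l .
\]
So $\cR^l\lesssim l^{-2\nu}$ for large $l$, and thus $\int_{\{l<p<2l\}}|\chi|^h\lesssim1$. If $\max p\geq2l$, then $\int_{\{l<p<2l\}}|\chi|\geq\log2$, and H\"older's inequality bounds the measure of $\{l<p<2l\}$ from below. Only boundedly many disjoint such sets fit in $I$. Hence $\max p<\bar p$ when $\bar p$ is large, and the constraint is inactive.

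\smallskip
\noindent\textbf{Step 2: the Euler--Lagrange system.} Rescale $p$ so that $\cR=\nu(\nu+1)\cM$. The first-order conditions are then those of $\cR-\nu^2\cM$. Put $\psi:=(\chi-\kappa e)/M$. Variations of $e\geq0$ give
\begin{equation}\label{ELe}
\vartheta W(e,\sigma)=\max\Big\{\vartheta,\ (\psi+\kappa)^2+\frac{f^2}{p^2}\Big\}.
\end{equation}
Variations of $p$ show that $\psi$ is absolutely continuous, that $\psi(t_0)=\psi(t_1)=0$, and that
\begin{equation}\label{ELp}
\psi'+(L\omega-2\nu y)\psi=\nu M\psi^2+2\nu\kappa e\psi-\frac{\vartheta Q}\nu-(\nu+1+\nu e)f^2+(\nu+1)\frac{Mf^2}{p^2}.
\end{equation}
By \eqref{ELe}, $e$ is a locally Lipschitz function of $(t,p,\psi)$. So \eqref{ELp} and $p'=p(\kappa e+M\psi)$ form a system with unique solutions, one of which is $(p,\psi,e)\equiv(1,0,0)$. It remains to prove that $p(t_0)=1$.

\smallskip
\noindent\textbf{Step 3: $p(t_0)>1$ is impossible.} In this case $e=0$ near $t_0$. While $e=0$ we have $\psi=\chi$, and \eqref{ELp} says that $\tilde f:=f/p$ solves \eqref{yeq}. Apply Lemma \ref{coop} with $\varepsilon=0$. At $t_0$ we have $\chi=0$ and $X<0$, so both are negative afterwards. Since $\kappa+\zeta>0$,
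\[
(\psi+\kappa)^2+\frac{f^2}{p^2}-\vartheta=\frac X{\nu+1}+2(\kappa+\zeta)\chi<0 .
\]
By \eqref{ELe}, $e=0$ persists up to $t_1$. Then $\psi(t_1)<0$, a contradiction.

\smallskip
\noindent\textbf{Step 4: $p(t_0)<1$ is impossible.} In this case $e(t_0)>0$. Let $t_2\leq t_1$ be maximal with $e>0$ on $[t_0,t_2)$. At any point where $\psi=0$ and $e>0$, equations \eqref{ELe}, \eqref{ELp} and the bound $Q\leq\nu^2e(W-1)$ give
\[
\psi'\geq\vartheta(W-1)(\nu+1+e)+ef^2>0 .
\]
Hence $\psi>0$ on $(t_0,t_2)$. Moreover $e(t_2)=0$, since otherwise $t_2=t_1$ and $\psi(t_1)>0$.

For the rest of the proof, $C$ and $D$ stand for $pC(e,\sigma)$ and $pD(e,\sigma)$. Thus
\begin{equation}\label{norm}
\langle(C-Dx)^{-L}\rangle_\sigma=p^{-L},\qquad C-D\bar x=p/M .
\end{equation}
Set $c:=p(1+\psi/\kappa)$, so that $p'=\kappa(Mc-p)$. We claim that $C>c$ on $[t_0,t_2)$. This holds at $t_0$, where $c=p<C$. We derive three relations between $c$, $C$ and $D$.

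First, add \eqref{keq} to \eqref{ELp}, and eliminate $Q$ by \eqref{Q}, Lemma \ref{family}(i) and \eqref{ELe}. For $\hat\psi:=\psi+\kappa=\kappa c/p$ this gives
\[
\hat\psi'+(L\omega-2\nu y+2\nu\kappa)\hat\psi+M\hat\psi^2=(L+1-\sigma)\vartheta C/p .
\]
Using \eqref{keq} once more, we get
\begin{equation}\label{r1}
\kappa c'=(L+1-\sigma)\vartheta\,(C-c).
\end{equation}

Second, differentiate the first identity in \eqref{norm}. By Lemma \ref{family}(iv), there is $\iota=\iota(t)\in[0,1]$ such that, almost everywhere,
\begin{equation}\label{r2}
C'+\kappa(C-c)=\bar x\Big(D'+\kappa D-\frac{\iota\sigma'}{2\sigma}D\Big).
\end{equation}

Third, let $\varsigma:=\kappa^2/\vartheta$, so that $\varsigma'=2\kappa(1-\varsigma)(1+E/\vartheta)$. Equation \eqref{ELe} reads $C^2-D^2=1+\varsigma(c^2-1)$. Differentiating it gives
\begin{equation}\label{r3}
C(C'+\kappa C)-D(D'+\kappa D)=\varsigma cc'+\kappa c^2+\frac{\kappa E}\vartheta(c^2-C^2+D^2).
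\end{equation}

Eliminating $D'$ between \eqref{r2} and \eqref{r3}, we arrive at
\begin{multline*}
\Big(C-\frac D{\bar x}\Big)\big(C'+\kappa(C-c)\big)\\
=\varsigma cc'-\kappa(C-c)\Big(c+\frac{(C+c)E}\vartheta\Big)+D^2\Big(\frac{\kappa E}\vartheta+\frac{\iota\sigma'}{2\sigma}\Big).
\end{multline*}
The last term is non-negative by Proposition \ref{ric}(iii), and $C-D/\bar x>0$ by Lemma \ref{family}(ii). In view of \eqref{r1}, we obtain $(C-c)'\geq A_3(C-c)$ with $A_3$ locally bounded on $[t_0,t_2)$. This proves the claim.

As $t\to t_2$ we have $e\to0$ and $C\to p$. The claim gives $c(t_2)\leq p(t_2)$, and hence $\psi(t_2)=0$. Passing to the limit in \eqref{ELe} from the left, we get $p(t_2)=1$. By uniqueness $p\equiv1$, a contradiction.
\end{proof}

\section{The exact range of symmetry}\label{secproof}

\begin{proof}[Proof of Theorem \ref{main}]
(b) Let $\varphi$ be an eigenfunction for $-\mu(a)$ and let $\theta_1$ be a coordinate function on $\Sp^\ell$. The function $\varphi\theta_1$ is orthogonal to $U^{q-1}$. The second variation of $\cE(v)/\|v\|_q^2$ at $U$ in this direction is a positive multiple of $\ell-\mu(a)<0$. Hence $S<S^*$.

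\smallskip
(c) If $\alpha<1$, pair \eqref{Gamma} with the maximizer of \eqref{mu}. By Lemma \ref{est}(i), this gives $\mu(a)<\alpha(a+\alpha)$. The quantity $\alpha(a+\alpha)$ increases with $a$. It is less than $\ell$ at $a=\ell-1$, and it equals $L-n>\ell$ at $a=2\nu-n$. Equation \eqref{a0} says that it equals $\ell$ at $a_0$. So $\ell-1<a_0<2\nu-n$ and $\mu(a_0)<\ell<\mu(2\nu-n)$. Now (c) follows from Lemma \ref{mono}.

\smallskip
(a) It suffices to prove that every extremal $v$ of \eqref{product} is independent of $\theta$. Indeed, $v$ is then a multiple of $U$ centred at some point, and dilations and translations along $N$ act transitively on $\Hy^{n+1}$.

Suppose first that $a\leq\ell-1$, where the argument is classical. Put $\tilde u=r^{1-m/2}v$. Then
\[
\cE(v)=\int_{\R^m}\Big(|\nabla\tilde u|^2-\frac{(k-2)^2-a^2}{4r^2}\tilde u^2\Big)dx,\qquad\|v\|_q^q=\int_{\R^m}|\tilde u|^qr^{\frac{q(m-2)}2-m}dx .
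\]
Schwarz symmetrization in $x''$ does not increase the first integral. The weight in the second is strictly decreasing in $r$, so that integral strictly increases unless $|\tilde u|$ is already symmetric \cite[Theorem 3.4]{LL}.

Now let Assumption \ref{A} hold. Let $v^*$ be obtained from $|v|$ by symmetric decreasing rearrangement in $\Hy^{n+1}$, for each $\theta$. This preserves the $L^2$- and $L^q$-norms, and it increases neither $\int|\nabla_{\Hy}v|^2$ nor $\int|\nabla_\theta v|^2$ (cf. \cite{Ba}). So $v^*$ is also an extremal. Write $v^*=Uw$, where $w=w(t,\theta)$ is smooth and positive. Omitting a constant factor in the volume element, we have
\begin{gather*}
\cE(v^*)=\int_0^\infty\varpi\int_{\Sp^\ell}\big(w_t^2+|\nabla_\theta w|^2+\nu(\nu+1)f^2w^2\big),\\
\|v^*\|_q^q=\nu(\nu+1)\int_0^\infty\varpi f^2\int_{\Sp^\ell}w^q .
\end{gather*}
Define $p(t)$ and $e(t)$ by \eqref{pe}, and let $\chi=p'/p$ and $M=1+e$. Then
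\[
\int_{\Sp^\ell}(w_t-\nu\kappa w)w^{q/2}=-\nu p^{-L}(\chi+\kappa).
\]
The Cauchy--Schwarz inequality therefore gives
\[
\int_{\Sp^\ell}w_t^2\geq\nu^2p^{-2\nu}\frac{(\chi+\kappa)^2}M+\nu\kappa\Big(\int_{\Sp^\ell}w^2\Big)'-\nu^2\kappa^2\int_{\Sp^\ell}w^2 .
\]
Set $\Phi:=\nu\varpi\kappa\big(\int_{\Sp^\ell}w^2-p^{-2\nu}\big)$. Using \eqref{keq} and \eqref{Q}, we obtain
\begin{multline*}
\varpi\int_{\Sp^\ell}\big(w_t^2+|\nabla_\theta w|^2+\nu(\nu+1)f^2w^2\big)\geq\Phi'+\varpi\,\mathcal D(w(t,\cdot))\\
+\varpi p^{-2\nu}\left[\nu^2\Big(\frac{(\chi+\kappa)^2}M-2\kappa\chi-\kappa^2+\vartheta e\Big)+\vartheta Q+\nu(\nu+1)f^2\right],
\end{multline*}
where $\mathcal D$ is as in Corollary \ref{fibre}, with parameters $\vartheta(t)$ and $\sigma(t)$. The expression multiplying $\nu^2$ equals $(\chi-\kappa e)^2/M+ef^2$. So the last line is exactly the integrand of $\cR_I$.

We have $\Phi(0)=0$. Also $\Phi\in L^1(0,\infty)$, because $v^*\in H^1$ and $H^1(\Sp^\ell)\subset L^{L/\nu}$. Integrate over $I=[t_0,t_1]$ and apply Proposition \ref{oned}. Then let $t_0\to0$, and let $t_1\to\infty$ along a sequence on which $\Phi\to0$. This yields
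\[
\cE(v^*)\geq\|U\|_q^{q-2}\|v^*\|_q^2+\int_0^\infty\varpi\,\mathcal D(w(t,\cdot))\,dt .
\]
Here $\|U\|_q^{q-2}=\cE(U)/\|U\|_q^2$. Since $v^*$ is an extremal, it follows that $S=S^*$ and $\mathcal D\equiv0$. By Corollary \ref{fibre}, $v^*$ does not depend on $\theta$. Consequently $\cE(v)\geq\cE(v^*)+\int|\nabla_\theta v|^2$, and so $\nabla_\theta v=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
The same substitution leads to \eqref{product} on $\Hy^{n+1}\times\Sigma$. At each point of $\Hy^{n+1}$, rearrange $|v|$ from $\Sigma$ to $\Sp^\ell$, using probability measures on both. This preserves Lebesgue norms. It does not increase $\int|\nabla_{\Hy}v|^2$, because rearrangement is a contraction in $L^2$. It does not increase $\int|\nabla_\Sigma v|^2$, by the L\'evy--Gromov inequality \cite{BM}. Theorem \ref{main}(a) now gives the inequality with the stated constant, and $v=U$ attains it.
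\end{proof}

\section{Examples}\label{secex}

\begin{example}\label{ex1}
Let $\beta>-k$ with $2(m+\beta)>m-2$, and take $q=2+2/(m+\beta)$. Then \eqref{mazya} becomes
\begin{equation}\label{exineq}
\int_{\R^m}|\nabla u|^2r^{2+\beta}dx\geq S\left(\int_{\R^m}|u|^qr^{1+\beta}dx\right)^{2/q}.
\end{equation}
Here $\nu=n+a$ and $\alpha=1/2$, and \eqref{yeq} is solved by $4(\nu+1)f^2=(a+1)\cosh^{-2}(t/2)$. This known solution (cf. \cite{FMS,MS}) corresponds to
\[
u_0=\big((1+r)^2+|x'|^2\big)^{-\frac{m+\beta}2}.
\]
The function $g=\cosh^{-b}(t/2)$ satisfies $\mathcal Lg=\mu g$ if
\[
b^2+(2a+n+1)b=2(a+1),\qquad4\mu=b(b+2a).
\]
The positive root $b$ lies in $(0,1)$ and increases with $a$, and so $\mu$ increases along this family. By Theorem \ref{main}, $u_0$ is an extremal of \eqref{exineq} if and only if
\[
\beta\leq k-3+\frac{n+1}2\,b_*,\qquad\text{where }b_*>0\text{ and }(n+2)b_*^2+(4k-6)b_*=4(k-1).
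\]
Rearrangement covers only $\beta\leq-2$.
\end{example}

\begin{example}
Let $N$ be a line in $\R^3$ and let $\beta>-2$ in Example \ref{ex1}. Rearrangement covers none of these values. We find that $u_0$ is an extremal exactly when $\beta\leq(\sqrt{13}-4)/3$. In particular,
\[
a_*=\frac{2+\sqrt{13}}3\qquad\text{for }n=1,\ k=2,\ q=\frac{9-\sqrt{13}}2 .
\]
\end{example}

\appendix
\section{Proof of Lemma \ref{family}}\label{app}

\noindent\textbf{Step 1: part (iv).} The expansion of $\langle(C-Dx)^{-L}\rangle_\sigma$ in powers of $D$ has only even terms. The term of order $2i$ is $D^{2i}\langle x^{2i}\rangle_\sigma$ times a positive factor independent of $\sigma$ and $D$, and
\[
\langle x^{2i}\rangle_\sigma=\prod_{l=1}^i\frac{2l-1}{\sigma+2l-1}.
\]
Thus $0\leq-\sigma\partial_\sigma\log\langle x^{2i}\rangle_\sigma\leq i$, which gives (iv). Such expansions also show that $C,M,W,F$ are smooth in $(\tau^2,\sigma)$, that $dC/d(\tau^2)>0$, and that $\bar x>0$ for $\tau>0$.

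\smallskip
\noindent\textbf{Step 2: part (i).} The identity $C-D\bar x=1/M$ restates the normalization of $P$. The function $w=P^{-\nu}$ satisfies
\[
-(1-x^2)w''+\sigma xw'+\nu(\sigma-\nu-1)w=\nu(\sigma-L-1)Cw^{1+1/\nu}+\nu(\nu+1)Ww^{1+2/\nu}.
\]
Testing with $w$ gives the formula for $F$. Testing with $\partial_\tau w$ gives $dF=\nu^2W\,dM$.

\smallskip
\noindent\textbf{Step 3: the parameter $e$.} For $\tau>0$ put
\[
\varrho:=M\Big(C-\frac D{\bar x}\Big)=1-\frac{\tau(1-\bar x^2)}{\bar x(1-\tau\bar x)},\qquad j:=(L+1)(1-\varrho)-\sigma .
\]
As $\tau\to0$ we have $\bar x\sim(L+1)\tau/(\sigma+1)$. So $j\to1$ and $\varrho\to(L-\sigma)/(L+1)$.

Integrate by parts, and apply Jensen's inequality to the strictly concave function $(1-x^2)/(1-\tau x)$. This gives
\[
\sigma\bar x=\frac{(L+1)\tau}M\Big\langle\frac{1-x^2}{1-\tau x}P^{-L-1}\Big\rangle_\sigma<(L+1)\tau\,\frac{1-\bar x^2}{1-\tau\bar x}.
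\]
Hence $j>0$ and $\varrho<1$.

The normalization gives $dC=\bar x\,dD$, so $M\,dW=2\varrho\,dC$. Differentiating the formula for $F$ and comparing with $dF=\nu^2W\,dM$, we get
\begin{equation}\label{dM}
j\,dC=W\,dM,\qquad\frac{d\log W}{d\log M}=2b,\qquad b:=\frac\varrho j .
\end{equation}
Thus $dM/d(\tau^2)>0$ on $[0,1)$. As $\tau\to1$ we have $\langle(1-\tau x)^{-s}\rangle_\sigma\asymp(1-\tau)^{\sigma/2-s}$ for $s>\sigma/2$. Therefore $M\asymp(1-\tau)^{-\sigma/(2L)}\to\infty$, and $\tau^2\mapsto e$ is a diffeomorphism onto $[0,\infty)$.

\smallskip
\noindent\textbf{Step 4: part (ii).} Let $V:=WM^2$. The definitions give $V-1=(1+\varrho)(CM-1)$. Differentiating this identity with the help of \eqref{dM}, we find
\begin{equation}\label{drho}
\frac{dV}{d\log M}=2V(1+b),\qquad\frac{d\varrho}{d\log M}=\frac{V(1+b-1/j)-jb}{CM-1}.
\end{equation}
We claim that $j\leq1$. Otherwise there is an interval which starts at a point where $j=1$, possibly $\tau=0$, and on which $j>1$ and $\varrho>0$. There $V>1$, so the numerator in \eqref{drho} exceeds $(1-1/j)(1-\varrho)>0$. Then $\varrho$ increases and $j$ decreases on this interval, which is absurd. Hence $j\leq1$. It follows that $b\geq\varrho\geq(L-\sigma)/(L+1)$, which proves (ii).

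\smallskip
\noindent\textbf{Step 5: part (iii).} Use $V\in[1,\infty)$ as the variable. We have $j=(L+1-\sigma)/(1+(L+1)b)$, and \eqref{drho} becomes
\[
\frac{db}{dV}=\frac{1+(L+1)b}{2V(V-1)(1+b)}\,\Psi\Big(\frac1j\Big),\qquad\Psi(i):=(i+b)\Big(V(1+b-i)-\frac bi\Big).
\]
The initial value is $b(1)=(L-\sigma)/(L+1)$. For fixed $V\geq1$ and $b>0$,
\[
\Psi'(i)=V(1-2i)+b^2/i^2<0\qquad\text{whenever }i\geq1\text{ and }i>b .
\]
Let $\sigma_1<\sigma_2$, so that $b_1(1)>b_2(1)$. At a first point where $b_1=b_2=b$, we would have $1/j_2>1/j_1\geq1$ and $1/j_1>b$. Then $db_1/dV>db_2/dV$ at that point, which is impossible. So $b_1>b_2$ for all $V$. By \eqref{drho}, $V_1\geq V_2$ at equal values of $M$, which proves (iii). \qed

\end{document}
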